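# Closed minimal submanifolds with prescribed connected summands

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $M$ be a closed, connected, smooth manifold of dimension $n\ge 3$. We show that $M$ is a connected summand of a closed embedded minimal submanifold of a round sphere, and of a closed immersed minimal submanifold of $S^{4n+1}$. For flat tori we determine the possible summands in every codimension: $M$ occurs in a given flat $N$-torus, $N>n$, if and only if $M$ minus a point immerses in $\mathbb R^N$. In particular, every closed orientable $3$-manifold is a summand of a closed immersed minimal hypersurface in every flat $4$-torus. In all cases the other summands are copies of $M$, with either orientation, and of $S^1\times S^{n-1}$.

## Introduction

For surfaces, minimality places almost no restriction on topology. Lawson [La70] immersed every closed surface except $\mathbb{RP}^2$ minimally in $S^3$, and Bryant [Br82] realized every compact Riemann surface in $S^4$. Every flat $3$-torus contains minimal surfaces of arbitrarily large genus [Tr08], and there are equally complete results for open surfaces ([FMM12], [AFL16]).

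It is a basic problem to decide which closed manifolds of dimension $n\ge3$ are minimal in a sphere or in a flat torus. The study of the second case goes back to Nagano and Smyth [NaSm75]. The examples known to us come from group actions ([Hs66], [HsLa71], [CaSc23]), from isoparametric or complex geometry, from products, or from gluing copies of such examples [KaZo24]. None of these methods starts from an arbitrary manifold.

In this paper we solve the problem up to connected sum. For spheres there is no obstruction: every closed manifold is a summand of a closed embedded minimal submanifold (Theorem 5.3). For flat tori the only obstruction is the one from immersion theory, even in codimension one (Theorem 4.1). It follows that every prime $3$-manifold occurs in the prime decomposition of a closed minimal $3$-fold, and that every finitely presented group is a free factor of the fundamental group of a closed minimal $4$-fold. We do not prove that the other summands can be dispensed with. For spheres we leave this as Conjecture A.

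The construction begins with any immersion $f\colon M\to\mathbb R^N$, minimal or not. We attach many small half catenoids to $f(M)$ and continue each of them by the point reflection in its centre. The result is periodic, and when the periods are fixed the necks act as stiff springs which hold $f(M)$ in place. A small perturbation is then minimal. To reach a sphere we wrap the periodic submanifold around a Clifford torus.

Several ingredients have precedents. Joining two sheets by many catenoids is the doubling method of Kapouleas and Yang [KaYa10]; see also [Tr08] and, in higher dimensions, [FaPa00] and [KaZo24]. There the sheets are nearly minimal from the start. Here they are $f(M)$ and $-f(M)$, and the periods absorb the distance between them. The stiffness is the screening by many small holes known from [RaTa75] and [CiMu82]. Closing up an equivariant minimal immersion by a rationality condition is classical (cf. [HsLa71], [Br85], and [LWX25] for flat tori).

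## 1. The catenoid

Throughout, $n\ge 3$. For an immersion $F$ into a Euclidean space we write $A$ for the second fundamental form, $H=\operatorname{tr}A$ for the mean curvature vector, and $\perp$ for the normal projection. The derivative at $V=0$ of the map $V\mapsto H(F+V)^\perp$ on normal fields is the Jacobi operator
$$LV=\Delta^\perp V+\sum_{i,j}\langle V,A_{ij}\rangle A_{ij}.$$
It is elliptic and formally self-adjoint, whether or not $F$ is minimal. The symbols $\nabla$ and $\Delta$ will act on Euclidean components. Then $L-\Delta$ has order one, with first order coefficients $O(|A|)$ and zero order coefficients $O(|A|^2+|\nabla A|)$. Kato's inequality gives, in the weak sense,
$$\Delta|V|\ge-|A|^2|V|-|LV|.\tag{1.1}$$

Set
$$\zeta(r)=\int_r^\infty\frac{ds}{\sqrt{s^{2n-2}-1}},\qquad h=\zeta(1).$$
As $r\to\infty$ we have $\zeta(r)=\frac{r^{2-n}}{n-2}+O(r^{4-3n})$, and this expansion may be differentiated. The catenoid
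$$\mathcal C=\{(x,z)\in\mathbb R^n\times\mathbb R:\ |x|\ge1,\ z=\pm(h-\zeta(|x|))\}$$
is a smooth embedded minimal hypersurface, invariant under $y\mapsto-y$. We call $\{|x|=1\}$ its *waist*. The bounded Jacobi fields of $\mathcal C$ are known (cf. [FaPa00]). We need a sign in their asymptotics, so we include the computation.

**Lemma 1.1.** *Regard $\mathcal C$ as a submanifold of $\mathbb R^{n+1}\oplus\mathbb Re$. Let $V$ be a bounded normal field with $LV=0$ and $V(-y)=-V(y)$. Then $|V|$ has a limit $\mu$ at infinity, and there are constants $C,R_0$ depending only on $n$ such that*

(i) *$|V|\le C\mu$ everywhere;*

(ii) *$|V|\le(1-\zeta(R)/h)\,\mu$ on $\{|x|=R\}$ for all $R\ge R_0$.*

*Proof.* Write $V=\varphi\,\mathbf n+\varphi_e\,e$, where $\mathbf n$ is the unit normal in $\mathbb R^{n+1}$. Then $(\Delta+|A|^2)\varphi=0$ and $\Delta\varphi_e=0$. The metric is $ds^2+r(s)^2g_{S^{n-1}}$, with $r\sim|s|$ at both ends. We expand in spherical harmonics of degree $j$ and eigenvalue $\lambda_j$.

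In degree $0$ the solutions $\varphi$ are spanned by $\langle\mathbf n,\partial_z\rangle$ and $\langle\mathbf n,y\rangle$. In degree $1$ the horizontal translations give the positive solution $r^{1-n}$. Hence a radial coefficient $r^{1-n}u$ of degree $j\ge1$ satisfies
$$(r^{1-n}u')'=(\lambda_j-\lambda_1)\,r^{-1-n}u.$$
If $u$ is not constant, then after changing the signs of $u$ and $s$ we have $u,u'>0$ at some point. From there on $r^{1-n}u'$ does not decrease, so $r^{1-n}u$ grows at least linearly. Thus $\varphi\mathbf n$ is a combination of $y^\perp$ and the normal part of a constant vector.

For $\varphi_e$ the solutions of degree $0$ are spanned by $1$ and $z$. In degree $j\ge1$ the equation is $(r^{n-1}u')'=\lambda_jr^{n-3}u$. For a nonzero solution the same normalization gives $u'\ge c/r$ near one end, so $u$ is unbounded.

Normal parts of constant vectors are even under $y\mapsto-y$. Therefore $V=a\,y^\perp+b\,ze$ with constants $a,b$. On the upper half of $\mathcal C$, where $z=h-\zeta(r)$,
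$$|y^\perp|=\frac{|z-rz_r|}{\sqrt{1+z_r^2}}.$$
This is bounded, tends to $h$, and is at most $z$ for large $r$. Both assertions follow, with $\mu=h\sqrt{a^2+b^2}$. $\square$

## 2. Pinned submanifolds

Let $M$ be closed and connected, let $f\colon M\to\mathbb R^N$ be an immersion, and let $E$ be a Euclidean space containing $\mathbb R^N$. We allow $f$ to vary in a compact family of smooth immersions. For small $\delta>0$ put $\ell=\log(1/\delta)$ and choose $\tau$ such that
$$\Lambda:=\tau^{n-1}\delta^{-n}\in[\ell,2\ell],\qquad h\tau\in\mathbb Q.$$
Both $\tau/\delta$ and $\delta^2/\tau$ are bounded by positive powers of $\delta$.

Implied constants may depend on the family of immersions and on the constant $C_0$ below. They do not depend on $\delta$ or on $\dim E$. The symbol $O^*$ denotes a bound up to a power of $\ell$, and $o(\cdot)$ refers to $\delta\to0$.

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\psi$, supported in $[1,2]$, by
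$$\psi(|x|)=\tfrac1{n-2}\,\Delta_{\mathbb R^n}\big(\chi(|x|)\,|x|^{2-n}\big)\qquad(x\neq0).$$

*Definition* 2.1. A *system of pins* consists of points $p_i\in M$, numbers $\tau_i\in[\tau/C_0,C_0\tau]$, unit vectors $\nu_i\in E$ normal to $f$ at $p_i$, and points $c_i\in E$, for $1\le i\le k$. With $r_i$ the distance from $p_i$ in the metric $g_f$ induced by $f$, we require:

(P1) the $p_i$ are $\delta/C_0$-separated and $C_0\delta$-dense;

(P2) $|c_i-f(p_i)-h\tau_i\nu_i|\le C_0\delta^2$;

(P3) the field $B=\sum_i\tau_i^{n-1}(\delta\ell)^{-n}\psi(r_i/\delta\ell)\,\nu_i$ satisfies $|B|\le C_0$.

At any point the sum $B$ has $O(\ell^n)$ nonzero terms, each of size $O(\ell^{1-n})$ and varying on the scale $\delta\ell$. So $\delta|\nabla B|\lesssim1$ holds automatically, while (P3) asks for a little cancellation.

*Example* 2.2. Take a maximal $\delta$-separated set for a fixed metric on $M$. In both of the following cases the $c_i$ may be any points satisfying (P2).

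(a) Suppose $\dim E>n$. Replace each point by two points at distance $\delta/3$. Give them equal $\tau_i$, and unit normals whose sum is $O(\delta)$. Each pair contributes $O(\ell^{-n})$ to $B$, so (P3) holds.

(b) Let $E=\mathbb R^N\oplus\mathbb R^k$, and let $\nu_1,\dots,\nu_k$ be the standard basis of $\mathbb R^k$. By orthogonality $|B|\lesssim\ell^{1-n/2}$, so (P3) holds.

*The approximate solution.* On $X_+=M\setminus\bigcup_i\{r_i<\tau_i\}$ consider
$$\tilde F=f+\sum_i\chi(r_i/\delta\ell)\,\tau_i\,\zeta(r_i/\tau_i)\,\nu_i .$$
On the ball $r_i\le\delta/3C_0$ use normal coordinates $x\in df(T_{p_i}M)$. The map
$$K_i(x)=c_i+x-\tau_i\big(h-\zeta(|x|/\tau_i)\big)\nu_i$$
parametrizes one half of a catenoid with centre $c_i$. On this ball $\tilde F=K_i+S_i$, where
$$D^jS_i=O^*(\delta^{2-j})\qquad(j\ge0).\tag{2.1}$$
This follows from (P2), Taylor's formula for $f$, and $\tau^{n-1}\delta^{2-n}=\Lambda\delta^2$. We define
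$$F_0=K_i+\big(1-\chi(r_i/2\tau_i)\big)S_i$$
on these balls, and $F_0=\tilde F$ elsewhere.

Let $X_-$ be a second copy of $X_+$. For each $i$, glue the point $x$ of the $i$-th boundary sphere of $X_+$ to the point $-x$ of the $i$-th boundary sphere of $X_-$. This gives a closed manifold $X$ with an involution $\sigma$ exchanging $X_+$ and $X_-$. Across the $i$-th waist $F_0$ continues as $2c_i-F_0\circ\sigma$, completing the catenoid, and we take the smooth structure there from the catenoid.

In this way $F_0$ becomes a multivalued immersion of $X$. Its differential is single valued, $\sigma^*dF_0=-dF_0$, and its periods form the group
$$P=\Big\{2\sum_i\lambda_ic_i:\ \lambda_i\in\mathbb Z,\ \sum_i\lambda_i=0\Big\}.$$
Loops in $X_\pm$ have period zero. Write $M'=\overline M$ if $M$ is oriented and $n$ is even, and $M'=M$ otherwise. The antipodal map of $S^{n-1}$ has degree $(-1)^n$, so
$$X\cong M\,\#\,M'\,\#\,(k-1)(S^1\times S^{n-1}).\tag{2.2}$$

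*Weights.* Extend $r=\min_ir_i$ to a $\sigma$-invariant function on $X$, so that $\tau\lesssim r\lesssim\delta$. Put
$$W=\Lambda+\tau^nr^{-n-1},\qquad w=(\tau/r)^{n-1}+\Lambda\tau^{1/2}.$$
We also write $v$ for any quantity of the form $(\tau/r)^{n-1}+\ell^C\delta$.

Since $W\ge W^{2/(n+1)}\ge\tau^{2n/(n+1)}r^{-2}$ and $\tau^{n-1}\ge\delta^n$, we have
$$\tau/r\lesssim\delta\tau r^{-2}\le\delta^{1/(n+1)}\,W.\tag{2.3}$$
The power of $\delta$ absorbs all powers of $\ell$. From (2.3) and the definitions one reads off
$$v\lesssim w\lesssim1,\qquad r^2W\lesssim\tau,\qquad rW\lesssim w,\qquad w^2/r\lesssim W,\qquad v\tau r^{-2}\lesssim W.\tag{2.4}$$

**Lemma 2.3.** *Let $g$, $A$ and $H$ refer to $F_0$. Then*

(i) *$r^{j+1}|\nabla^jA|\lesssim v$ for each $j$;*

(ii) *$|g-g_f|+r|\nabla(g-g_f)|\lesssim v$ on the set where $r_i\ge2\tau_i$ for all $i$;*

(iii) *$|H|+r|\nabla H|\lesssim W/\ell$.*

*Proof.* Assertions (i) and (ii) follow from (2.1) and the expansion of $\zeta$. We prove (iii).

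For $r_i\le2\tau_i$ we have $H=0$. For $2\tau_i\le r_i\le4\tau_i$, (2.1) gives $H=O^*(\delta^2/\tau^2)$. This suffices, because $W\gtrsim1/\tau$ there.

Now let $4\tau_i\le r_i\le\delta/3C_0$. In coordinates $H(F)=\mathcal A(DF)D^2F$ for a smooth function $\mathcal A$ whose bounds do not depend on $\dim E$. When $DF$ is the inclusion of the tangent plane at $p_i$, this is the normal part of the flat Laplacian $\Delta_xF$. As $K_i$ is minimal,
$$\begin{aligned}H(F_0)&=\big(\mathcal A(DK_i+DS_i)-\mathcal A(DK_i)\big)D^2K_i+\mathcal A(DK_i+DS_i)D^2S_i\\&=(\Delta_xS_i)^\perp+O^*\big(\delta\tau^{n-1}r^{-n}+(\tau/r)^{n-1}+\delta\big).\end{aligned}$$
By (2.3) the error is $o(W/\ell)$.

The contribution of $f$ to $\Delta_xS_i$ is $O(1)$. Each of the other pins contributes its term of $B$, up to $O^*(\delta+(\tau/\delta)^{2n-2})$, and the $i$-th term of $B$ vanishes here. Hence $\Delta_xS_i=B+O(1)=O(1)$ by (P3), and $1\le W/\ell$.

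Where $r\ge\delta/3C_0$ the same computation applies, with a tangent plane of $f$ in place of $K_i$. Finally, applying $r\nabla$ preserves each of these bounds, since $\delta|\nabla B|\lesssim1$. $\square$

## 3. The Jacobi operator

Let $L$ be the Jacobi operator of $F_0$. A field $V$ on $X$ is called *odd* if $V\circ\sigma=-V$. The field $H(F_0)$ is odd, and $L$ preserves odd normal fields.

For a small $c>0$, the ball of radius $cr(y)$ about $y\in X$ has uniformly bounded geometry after rescaling by $1/r(y)$. Let $[\![T]\!](y)$ be the scale invariant $C^{0,1/2}$ norm of a tensor $T$ on this ball. We use the norms
$$\|V\|=\sup_X\Big(\frac{|V|}{\tau}+\frac{|\nabla V|+r[\![\nabla^2V]\!]}{w}\Big),\qquad\|Z\|'=\sup_X\frac{[\![Z]\!]}{W}.$$

The principal part of $L$ is scalar. So the interior Schauder estimates hold with constants independent of $\dim E$, as one sees by applying the scalar estimates to $\langle V,e\rangle$ for all unit vectors $e$. With (2.4) they give
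$$r|\nabla V|+r^2[\![\nabla^2V]\!]\lesssim\sup|V|+\tau\|LV\|'.\tag{3.1}$$

*The maximum estimate.* For $R\ge 4$ let $D_R\subset X_+$ be the set where $r_i\ge R\tau_i$ for all $i$.

**Lemma 3.1.** *There are constants $c,C,R_1>0$ with the following property. For each $R\ge R_1$ and all sufficiently small $\delta$ there is a function $u$ on $D_R$ with*
$$0\le u\le CR^{2-n},\qquad\Delta u\ge cW/\tau.$$

*Proof.* Let $\eta$ be smooth and nondecreasing, with $\eta(t)=(t/2C_0)^n$ for $t\le C_0$ and $\eta(t)=1$ for $t\ge3C_0$. Put $U(s)=\int_s^\infty(1-\eta(t))t^{1-n}dt$. The flat Laplacian of $U(|x|)$ is $|x|^{1-n}\eta'(|x|)$. It is nonnegative, and it is a positive constant for $0<|x|\le C_0$. Set
$$u=\sum_i\Big((\tau/\delta)^{n-2}U(r_i/\delta)+\chi(r_i/C_0\delta)\,(\tau/r_i)^{n-1}\Big).$$
The supports of the terms have bounded overlap, so $0\le u\lesssim R^{2-n}$ on $D_R$.

First compute the Laplacian of each term as a radial function in flat space. By (P1) the terms containing $U$ contribute at least $c\tau^{n-2}\delta^{-n}=c\Lambda/\tau$. The others contribute at least $(n-1)\tau^{n-1}r^{-n-1}-O(\Lambda/\delta)$. The total is at least $cW/\tau$.

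By Lemma 2.3(ii), passing to the metric $g$ causes an error $O(v\tau^{n-2}r^{-n})$. By (2.3) this is at most $(CR^{2-n}+o(1))W/\tau$ on $D_R$. $\square$

**Lemma 3.2.** *For small $\delta$, every odd normal field $V$ satisfies $\sup|V|\lesssim\tau\|LV\|'$.*

*Proof.* Suppose not. Then there are systems of pins with $\delta\to0$, and fields $V$, such that $\sup|V|=1$ and $\tau\|LV\|'\to0$. Fix a large $R$. After passing to a subsequence, $\sup_{D_R}|V|$ has a limit $m$.

Let $y_\delta$ be any sequence of points with $r_i(y_\delta)\le R\tau_i$ for some $i=i(\delta)$. Choose an $(n+2)$-dimensional subspace $E_0$ containing $df(T_{p_i}M)$, $\nu_i$ and $V(y_\delta)$, enlarging $E$ if necessary. By (2.1) the immersions $(F_0-c_i)/\tau_i$ converge to $\mathcal C$, smoothly on compact sets. The Jacobi operator of the exact catenoid in $E$ commutes with the orthogonal projection onto $E_0$.

By (3.1), a subsequence of the projections of $V$ onto $E_0$ therefore converges to a field $V_\infty$ as in Lemma 1.1. Its limit at infinity satisfies $\mu\le m$, and $|V(y_\delta)|$ converges to the value of $|V_\infty|$ at the limit point.

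We apply this twice. If a maximum point of $|V|$ lies outside $D_R\cup\sigma D_R$, we take it as $y_\delta$. Lemma 1.1(i) then shows that in all cases $m\ge c_1$, with $c_1>0$ independent of $R$. Next we take as $y_\delta$ a maximum point of $|V|$ on $\partial D_R$. Lemma 1.1(ii) gives
$$\limsup\ \sup_{\partial D_R}|V|\le(1-\zeta(R)/h)\,m.\tag{3.2}$$

On $D_R$, Lemma 2.3(i) and (2.3) give $|A|^2\le(CR^{1-n}+o(1))W/\tau$. Also $|LV|=o(W/\tau)$. By (1.1) and Lemma 3.1, the function $|V|+C'R^{1-n}u$ is subharmonic on $D_R$ for small $\delta$, with $C'$ independent of $R$. The maximum principle and (3.2) yield
$$m\le(1-\zeta(R)/h)\,m+C''R^{3-2n}.$$
Since $m\ge c_1$ and $\zeta(R)\ge R^{2-n}/(n-2)$, this is false for large $R$. $\square$

*Derivatives.* The bound (3.1) is too weak for the nonlinear terms away from the necks. It can be improved by potential theory on $M$.

**Proposition 3.3.** *For small $\delta$ the operator $L$ is invertible on odd normal fields, and $\|V\|\lesssim\|LV\|'$.*

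*Proof.* By Lemma 3.2, $L$ is injective on odd fields. Being elliptic and self-adjoint, it is invertible.

Let $\|LV\|'=1$. Lemma 3.2 and (3.1) give
$$|V|+r|\nabla V|+r^2[\![\nabla^2V]\!]\lesssim\tau.\tag{3.3}$$
By Lemma 2.3(i) and (2.4) it follows that $[\![\Delta V]\!]\lesssim W+v\tau r^{-2}\lesssim W$.

Put $\tilde V=V\prod_i(1-\chi(r_i/2\tau_i))$ on $X_+$, and extend it by zero to $M$. The cutoff terms in its Laplacian are $O(1/\tau)$ and occur where $W\gtrsim1/\tau$. By Lemma 2.3(ii), replacing $g$ by $g_f$ causes an error $O(v\tau r^{-2})$. So $|\Delta_{g_f}\tilde V|\lesssim W$ on $X_+$. The interior gradient estimate on a $g_f$-ball of radius $s=\tau^{1/2}$ gives
$$|\nabla\tilde V(y)|\lesssim\frac\tau s+\int_{B(y,s)\cap X_+}\frac{W(y')}{\operatorname{dist}(y,y')^{n-1}}\,dy'.$$

The constant $\Lambda$ in $W$ contributes $O(\Lambda s)$. The function $\tau^nr_i^{-n-1}$ on $\{r_i\ge\tau_i\}$ has integral $O(\tau^{n-1})$ and contributes $O(\tau^{n-1}r_i(y)^{1-n})$. Only pins with $r_i(y)\lesssim s$ occur. The nearest one gives $O((\tau/r)^{n-1})$, and by (P1) the others together give $O(\tau^{n-1}\delta^{-n}s)=O(\Lambda s)$.

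Hence $|\nabla V|\lesssim w$ wherever all $r_i\ge4\tau_i$. On the remaining set $w\gtrsim1$, and the same bound follows from (3.3). Finally, the Schauder estimate for $\Delta$, applied to $V-V(y)$, gives $r[\![\nabla^2V]\!]\lesssim w+rW\lesssim w$. $\square$

**Theorem 3.4.** *For every system of pins with $\delta$ sufficiently small there is an odd normal field $V$, with $\|V\|\lesssim1/\ell$, such that $F=F_0+V$ is a smooth minimal immersion. It has the same periods as $F_0$, and its Jacobi operator is invertible on odd normal fields. If $f,\tau_i,\nu_i,c_i$ depend smoothly on parameters, then $F$ depends continuously on them.*

*Proof.* Write $H(F_0+V)^\perp=H(F_0)+LV+Q(V)$. From the formula $H=\mathcal A(DF)D^2F$, the remainder $Q(V)$ is a sum of terms of the types $\nabla V\cdot\nabla^2V$ and $A\cdot\nabla V\cdot\nabla V$, with coefficients depending smoothly on $dF_0$ and $\nabla V$. Since $|A|\lesssim w/r$ and $w^2/r\lesssim W$, we get
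$$\|Q(V_1)-Q(V_2)\|'\lesssim(\|V_1\|+\|V_2\|)\,\|V_1-V_2\|$$
on a ball of fixed small radius. By Lemma 2.3(iii), $\|H(F_0)\|'\lesssim1/\ell$. Proposition 3.3 now shows that $V\mapsto-L^{-1}(H(F_0)+Q(V))$ is a contraction on a ball of radius $O(1/\ell)$ in the space of odd fields.

At the fixed point, $H(F)$ is normal to $F$ and tangent to $F_0$. The two tangent spaces are close, so $H(F)=0$. Smoothness follows from elliptic regularity, and continuous dependence from the contraction principle.

The operator $L+DQ(V)$ is invertible. Since $F$ is minimal, this operator is the Jacobi operator of $F$ composed with the projections between the two normal bundles, which are isomorphisms. $\square$

*Remark* 3.5. On $X_+$ we have $F-f=O(\tau)$, and $|dF-df|\lesssim w$ wherever all $r_i\ge2\tau_i$. Both $\int w$ and the total volume $O(k\tau^n)$ of the necks tend to zero. So the minimal submanifolds $F(X_+)$ converge as varifolds to $f(M)$, although $f$ was arbitrary. The mean curvature of $f$ is carried by the flux through the waists.

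## 4. Flat tori

We use the immersion theorem of Hirsch [Hi59]: for $N>n$, an $n$-manifold immerses in $\mathbb R^N$ if and only if its tangent bundle embeds in the trivial bundle of rank $N$.

**Theorem 4.1.** *Let $N>n\ge3$, let $T=\mathbb R^N/\Gamma$ be a flat torus, and let $M$ be a closed connected $n$-manifold.*

(i) *If $M$ immerses in $\mathbb R^N$, then $M\,\#\,M'\,\#\,b(S^1\times S^{n-1})$ admits a minimal immersion into $T$ for infinitely many $b$.*

(ii) *$M$ is a connected summand of a closed manifold minimally immersed in $T$ if and only if $M$ minus a point immerses in $\mathbb R^N$.*

*Proof.* (i) Use Example 2.2(a) with $E=\mathbb R^N$. Condition (P2) allows us to choose all $c_i$ in $\delta^2\Gamma$. Then $P\subset\delta^2\Gamma$, so $\delta^{-2}F$ is a minimal immersion of $X$ into $T$. The assertion follows from (2.2), because $k\to\infty$ as $\delta\to0$.

(ii) Let $M_0$ be $M$ with an open ball removed. If $M$ is such a summand, then $M_0$ immerses in the parallelizable manifold $T$. By Hirsch's theorem its interior immerses in $\mathbb R^N$.

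Conversely, let $M_0$ immerse in $\mathbb R^N$ with normal bundle $\nu$. The double $D=\partial(M_0\times[0,1])$ is a connected sum of two copies of $M$, oppositely oriented if $M$ is orientable. If $\pi\colon D\to M_0$ is the projection, then $TD\oplus\mathbb R\cong\pi^*TM_0\oplus\mathbb R$. So $TD\oplus\pi^*\nu$ is stably trivial. Its rank $N$ exceeds $\dim D$, so it is trivial. Hence $D$ immerses in $\mathbb R^N$, and (i) applies to $D$. $\square$

**Corollary 4.2.** *Every closed connected orientable $3$-manifold is a summand of a closed immersed minimal hypersurface in every flat $4$-torus. For $n\ge4$, every finitely presented group is a free factor of the fundamental group of a closed immersed minimal hypersurface in every flat $(n+1)$-torus.*

*Proof.* Orientable $3$-manifolds are parallelizable. For $n\ge4$, embed a presentation $2$-complex in $\mathbb R^{n+1}$, and take for $M$ the boundary of a smooth regular neighbourhood. $\square$

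*Embeddings.* If each neck has its own direction, the sheets cannot meet.

**Proposition 4.3.** *Let $f$ be an embedding. Use the pins of Example 2.2(b), with the $\mathbb R^k$-component of $c_i$ equal to $h\tau_i\nu_i$. Then $P$ is discrete, and $F\colon X\to E/P$ is an embedding for small $\delta$.*

*Proof.* The $c_i$ are linearly independent, so $P$ is discrete. On $X_+$ the function $u_i=\langle F,\nu_i\rangle/h\tau_i$ equals $\zeta(r_i/\tau_i)/h+o(1)$, uniformly in $i$. In particular $-o(1)\le u_i\le1+o(1)$. A double point of $F$ gives points $x,y\in X_+$ and integers $\lambda_i$ of one of two kinds.

*Case 1: $F(x)+F(y)=2\sum\lambda_ic_i$ with $\sum\lambda_i=1$.* Here the two points of $X$ are $x$ and $\sigma y$. We have $u_i(x)+u_i(y)=2\lambda_i$ for all $i$. So one coefficient $\lambda_j$ equals $1$ and the others vanish. Moreover $u_j(x),u_j(y)\ge1-o(1)$, so both points satisfy $r_j\le4\tau_j$. On that part of $X$ the map $(F-c_j)/\tau_j$ is $C^1$-close to the embedding of a compact piece of $\mathcal C$. Hence $x=\sigma y$.

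*Case 2: $F(x)-F(y)=2\sum\lambda_ic_i$ with $\sum\lambda_i=0$.* Then $2\lambda_i=u_i(x)-u_i(y)$, so all $\lambda_i$ vanish. The $\mathbb R^N$-component of $F$ is $f+o(\tau)$, and $f$ is an embedding. Thus $x$ and $y$ have distance $o(\tau)$ in $M$.

If $r_j(x)\le3\tau_j$ for some $j$, then $x=y$ as in Case 1. Otherwise the $\mathbb R^N$-component of $F$ has differential $df+o(1)$ along the geodesic from $x$ to $y$, and again $x=y$. $\square$

Adding long complementary vectors to $P$, we obtain a minimal embedding of the manifold (2.2) into a flat torus of dimension $N+k$.

## 5. Spheres

*Wrapping around a Clifford torus.* Let $E=\mathbb R^q$, and let $F$ be as in Theorem 3.4. In the metric induced by $F$ define
$$I_\alpha=\int_{X_+}|dF_\alpha|^2\qquad(1\le\alpha\le q).$$
Then $\sum_\alpha I_\alpha=n\operatorname{vol}(X_+)$. In the next lemma $\delta$ is fixed.

**Lemma 5.1.** *Suppose that all $I_\alpha$ are positive. For small $\varepsilon>0$ there are a unit vector $a\in\mathbb R^q_{>0}$, an odd field $V$, and a map $\rho\colon X\to S^{q-1}\cap\mathbb R^q_{>0}$ such that*
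$$\Phi=\Big(\rho_\alpha\exp\frac{i\varepsilon(F_\alpha+V_\alpha)}{a_\alpha}\Big)_{\alpha=1}^q$$
*is a multivalued minimal immersion of $X$ into $S^{2q-1}\subset\mathbb C^q$. As $\varepsilon\to0$,*
$$V\to0\ \text{ in }C^2,\qquad a_\alpha^2\to\frac{I_\alpha}{n\operatorname{vol}(X_+)}.$$
*For a compact continuous family of immersions $F$, the vector $a$ is continuous in the parameter and the limits are uniform.*

*Proof.* At first let $a$ be any positive unit vector. Introduce coordinates $(y,\xi)\in\mathbb R^q\times a^\perp$ on the sphere by
$$z_\alpha=\rho_\alpha e^{i\varepsilon y_\alpha/a_\alpha},\qquad\rho=\frac{a+\varepsilon\xi}{|a+\varepsilon\xi|}.$$
The round metric divided by $\varepsilon^2$ becomes
$$|d\xi|^2+\sum_\alpha\Big(1+\frac{2\varepsilon\xi_\alpha}{a_\alpha}\Big)dy_\alpha^2+O(\varepsilon^2).$$
It is smooth in $(\varepsilon,a)$ up to $\varepsilon=0$, and invariant under all maps $(y,\xi)\mapsto(c\pm y,\xi)$.

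We look for an immersion $(F+V,\xi)$, where $V$ is odd and normal to $F$, and $\xi$ is $\sigma$-invariant with mean zero. The $y$-component of its mean curvature is odd, and the $\xi$-component is invariant. We ask that the part of the $y$-component normal to $F$ vanish, and that the $\xi$-component be a constant $b\in a^\perp$.

At $\varepsilon=0$ this holds for $(V,\xi)=0$. The linearization $(V,\xi)\mapsto(LV,\Delta\xi\bmod\text{constants})$ is invertible by Theorem 3.4. The implicit function theorem gives a solution $(V,\xi)=O(\varepsilon)$, smooth in $(\varepsilon,a)$.

Let $\operatorname{pr}$ be the projection onto $a^\perp$. The Christoffel symbols of the metric above show that the $\xi$-component of the mean curvature is
$$\Delta\xi-\varepsilon\operatorname{pr}\big(|dF_\alpha|^2/a_\alpha\big)_\alpha+O(\varepsilon^2).$$
Averaging over $X$ in the induced metric, we obtain
$$\frac{b(\varepsilon,a)}\varepsilon=-\frac1{\operatorname{vol}(X_+)}\operatorname{pr}\big(I_\alpha/a_\alpha\big)_\alpha+O(\varepsilon).$$
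The leading term is a multiple of the gradient of $\sum I_\alpha\log a_\alpha$ on $S^{q-1}$. This function has a nondegenerate maximum at $a_\alpha^2=I_\alpha/\sum_\beta I_\beta$. A second application of the implicit function theorem gives $a=a(\varepsilon)$ with $b=0$.

The mean curvature is then tangent to $F$ and normal to a nearby immersion, so it vanishes. Both applications of the implicit function theorem are continuous and uniform in compact families. $\square$

*Closing the periods.* For $\Phi$ to close up, the periods of $\varepsilon F_\alpha/a_\alpha$ must lie in $2\pi\mathbb Q$. But the radii $a_\alpha$ are determined by $F$. We shall control them by stretching the coordinate axes.

For $t\in\mathbb R^N$ let $f_t=(e^{t_1}f_1,\dots,e^{t_N}f_N)$, and let $\mathcal V(t)$ be its volume. The first variation formula gives $\partial_j\mathcal V=\int_M|d(f_t)_j|^2$, computed in the metric of $f_t$. Put
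$$\Theta^0_j(t)=t_j-\tfrac12\log\frac{\partial_j\mathcal V(t)}{n\mathcal V(t)}\qquad(1\le j\le N).$$

**Lemma 5.2.** *Let $N=2n$. There is an embedding $f\colon M\to\mathbb R^N$ for which $(\Theta_1^0,\dots,\Theta_N^0)$ is a local diffeomorphism at $t=0$.*

*Proof.* Start with a Whitney embedding. For each $n$-element set $J\subset\{1,\dots,N\}$ take a very flat embedded $n$-sphere, consisting mostly of two discs of radius $R$ parallel to the coordinate plane $\mathbb R^J$. Place these spheres disjointly and join them to $M$ by thin tubes. This does not change the diffeomorphism type.

As $R\to\infty$, the normalized distribution of the tangent planes tends to the uniform distribution on the planes $\mathbb R^J$. Hence $\mathcal V/\mathcal V(0)$ converges in $C^2$ near $0$ to a multiple of $\sum_J\exp(\sum_{j\in J}t_j)$.

For this limit, with $\beta=(n-1)/(N-1)$, the Jacobian matrix at $0$ has entries
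$$\tfrac12(1+\beta)\,\delta_{jj'}+\tfrac12(n/N-\beta).$$
Its eigenvalues are $1$ and $(1+\beta)/2$. So the Jacobian is invertible for large $R$. $\square$

**Theorem 5.3.** *Let $M$ be a closed connected manifold of dimension $n\ge3$. Among the manifolds*
$$j\,(M\,\#\,M')\ \#\ b\,(S^1\times S^{n-1})\qquad(j,b\ge1)\tag{5.1}$$

(i) *there is one which admits a minimal embedding into a round sphere;*

(ii) *there is one which admits a minimal immersion into $S^{4n+1}$.*

*Proof.* Let $N=2n$ and take $f$ from Lemma 5.2. For (i) use Example 2.2(b), so that $q=N+k$. For (ii) take $q=N+1$ and use Example 2.2(a) with the normals $\pm e_q$. In both cases each $\nu_i$ is $\pm e_\alpha$ for some $\alpha>N$. Choose
$$c_i=c_i'+h\tau\nu_i\in\mathbb Q^q,\qquad c_i'\in\mathbb Q^N,\quad|c_i'-f(p_i)|\le\delta^2,$$
and let $P_0\subset\mathbb Q^q$ be the corresponding group of periods.

Let $t=(t',t'')\in\mathbb R^N\times\mathbb R^{q-N}$ range over a small cube $|t|_\infty\le t_0$, and write $e^t$ for the diagonal matrix with entries $e^{t_\alpha}$. Keep $p_i$ and $\nu_i$, put $\tau_i=e^{t_\alpha}\tau$ when $\nu_i=\pm e_\alpha$, and use the centres $e^tc_i$. This is a system of pins for $f_{t'}$, with $C_0$ independent of $t$. Theorem 3.4 gives a continuous family of minimal immersions $F^t$ with periods $e^tP_0$.

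We compute the numbers $I_\alpha(t)$. By Remark 3.5,
$$\operatorname{vol}(X_+)=\mathcal V(t')+o(1),\qquad I_\alpha=\partial_\alpha\mathcal V(t')+o(1)\quad(\alpha\le N).$$

Now let $\alpha>N$. The function $F^t_\alpha$ is harmonic on $X_+$, so $I_\alpha$ is the sum over the waists of $\int F^t_\alpha\,\partial_\eta F^t_\alpha$, where $\eta$ is the outward conormal. On the $i$-th waist, $F^t-e^tc_i$ is odd under $\sigma$ and $\partial_\eta F^t$ is even. So the factor $F_\alpha^t$ may be replaced by the constant $(e^tc_i)_\alpha=h\tau_i\langle\nu_i,e_\alpha\rangle$. Moreover $\partial_\eta F^t=\nu_i+o(1)$ on this waist. If $k_\alpha$ is the number of pins with $\nu_i=\pm e_\alpha$, we get
$$I_\alpha=(1+o(1))\,k_\alpha\,h\,|S^{n-1}|\,\tau^ne^{nt_\alpha},$$
uniformly in $\alpha$ and $t$.

Extend $\Theta^0$ to $\mathbb R^q$ by
$$\Theta^0_\alpha(t)=\Big(1-\frac n2\Big)t_\alpha+\tfrac12\log\frac{n\mathcal V(t')}{k_\alpha h|S^{n-1}|\tau^n}\qquad(\alpha>N).$$
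This map is triangular, and $n\ne2$. By Lemma 5.2 it has a continuous inverse, with values in our cube, on the set $|y-\Theta^0(0)|_\infty\le2c$. The number $c>0$ does not depend on $\delta$.

Let $a(t,\varepsilon)$ be the vector given by Lemma 5.1 for $F^t$, and put $\Theta_\alpha(t,\varepsilon)=t_\alpha-\log a_\alpha(t,\varepsilon)$. By the computation above we can fix $\delta$ so that $|\Theta-\Theta^0|_\infty\le c$ on the cube for all small $\varepsilon$.

Choose positive rational numbers $\kappa_\alpha$ with $|\log\kappa-\Theta^0(0)|_\infty\le c$. By Brouwer's theorem the map
$$t\mapsto(\Theta^0)^{-1}\big(\log\kappa-\Theta(t,\varepsilon)+\Theta^0(t)\big)$$
has a fixed point $t=t(\varepsilon)$ in the cube. There $e^{t_\alpha}/a_\alpha=\kappa_\alpha$, so the immersion of Lemma 5.1 takes the form
$$\Phi=\big(\rho_\alpha e^{i\varepsilon\kappa_\alpha G_\alpha}\big)_\alpha,\qquad G=e^{-t}(F^t+V).$$
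The group of periods of $G$ is $P_0$.

Take $\varepsilon=2\pi/m$ for a large integer $m$, and put $\Gamma=\bigoplus_\alpha\kappa_\alpha^{-1}\mathbb Z$. Let $\tilde X\to X$ be the covering with group $P_0$ on which $G$ is single valued. Since $P_0$ and $\Gamma$ are rational, $P_0\cap m\Gamma$ has finite index in $P_0$. So $\Phi$ is a minimal immersion of the closed manifold
$$\hat X=\tilde X/(P_0\cap m\Gamma)$$
into $S^{2q-1}$.

The covering $\hat X\to X$ is trivial over $X_+$ and $X_-$. Thus $\hat X$ consists of equally many copies of $X_+$ and $X_-$, glued along spheres according to a connected graph. It is orientable if $M$ is. If $M$ is not, twisted handles can be exchanged for untwisted ones. Hence $\hat X$ is of the form (5.1). In case (ii) we have $2q-1=4n+1$, and the proof is complete.

It remains to show that $\Phi$ is injective in case (i). By Proposition 4.3 the $F^t$ form a compact family of embeddings. So $G\colon X\to\mathbb R^q/P_0$ is an embedding for large $m$, and $G$ is injective on $\tilde X$.

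Suppose that $\Phi(x)=\Phi(y)$ with $x,y\in\tilde X$. Then $\gamma=G(x)-G(y)$ lies in $m\Gamma$. The set $G(\tilde X)$ lies within a distance of the subspace $\mathbb RP_0$ which is bounded independently of $m$. This subspace is rational, so $\Gamma$ has discrete image in $\mathbb R^q/\mathbb RP_0$. For large $m$ it follows that $\gamma\in m(\Gamma\cap\mathbb RP_0)$.

If $m$ is sufficiently divisible, this last group is contained in $P_0$. Then $\gamma\in P_0\cap m\Gamma$, and the injectivity of $G$ gives $x=\gamma\cdot y$. So $x$ and $y$ define the same point of $\hat X$. $\square$

**Corollary 5.4.** *Every closed connected oriented manifold of dimension $n\ge3$ is the image, under a map of degree one, of a closed embedded minimal $n$-submanifold of a round sphere. For each $n\ge4$, every finitely presented group is a free factor of the fundamental group of such a submanifold.*

*Proof.* For the first assertion, collapse all summands in (5.1) except one copy of $M$. For the second, take $M$ as in the proof of Corollary 4.2. $\square$

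*Remark* 5.5. In a flat torus some additional summands are unavoidable. The coordinate differentials restrict to harmonic $1$-forms which span every cotangent space, so a closed minimal $n$-fold has first Betti number at least $n$.

In a sphere we know of no such obstruction. Our construction nevertheless needs the handles, because a neck which separates the submanifold has zero flux and cannot serve as a pin. The following therefore remains open.

*Conjecture* A. Every closed smooth manifold admits a minimal embedding into a round sphere.

## References

[AFL16] A. Alarcón, F. Forstnerič and F. J. López, Embedded minimal surfaces in $\mathbb R^n$, *Math. Z.* **283** (2016), 1–24.

[Br82] R. L. Bryant, Conformal and minimal immersions of compact surfaces into the 4-sphere, *J. Differential Geom.* **17** (1982), 455–473.

[Br85] R. L. Bryant, Minimal surfaces of constant curvature in $S^n$, *Trans. Amer. Math. Soc.* **290** (1985), 259–271.

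[CaSc23] A. Carlotto and M. B. Schulz, Minimal hypertori in the four-dimensional round sphere, *Ars Inven. Anal.* (2023).

[CiMu82] D. Cioranescu and F. Murat, Un terme étrange venu d'ailleurs, in *Nonlinear Partial Differential Equations and Their Applications, Collège de France Seminar* II, Pitman, 1982, 98–138.

[FaPa00] S. Fakhi and F. Pacard, Existence result for minimal hypersurfaces with a non-zero finite number of planar ends, *Manuscripta Math.* **103** (2000), 465–512.

[FMM12] L. Ferrer, F. Martín and W. H. Meeks III, Existence of proper minimal surfaces of arbitrary topological type, *Adv. Math.* **231** (2012), 378–413.

[Hi59] M. W. Hirsch, Immersions of manifolds, *Trans. Amer. Math. Soc.* **93** (1959), 242–276.

[Hs66] W.-Y. Hsiang, On the compact homogeneous minimal submanifolds, *Proc. Nat. Acad. Sci. U.S.A.* **56** (1966), 5–6.

[HsLa71] W.-Y. Hsiang and H. B. Lawson, Minimal submanifolds of low cohomogeneity, *J. Differential Geom.* **5** (1971), 1–38.

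[KaYa10] N. Kapouleas and S.-D. Yang, Minimal surfaces in the three-sphere by doubling the Clifford torus, *Amer. J. Math.* **132** (2010), 257–295.

[KaZo24] N. Kapouleas and J. Zou, Minimal hypersurfaces in $\mathbb S^4(1)$ by doubling the equatorial $\mathbb S^3$, preprint, 2024.

[La70] H. B. Lawson, Complete minimal surfaces in $S^3$, *Ann. of Math.* **92** (1970), 335–374.

[LWX25] Y. Lü, P. Wang and Z. Xie, Minimal isometric immersions of flat $n$-tori into spheres, arXiv:2504.13064.

[NaSm75] T. Nagano and B. Smyth, Minimal varieties and harmonic maps in tori, *Comment. Math. Helv.* **50** (1975), 249–265.

[RaTa75] J. Rauch and M. Taylor, Potential and scattering theory on wildly perturbed domains, *J. Funct. Anal.* **18** (1975), 27–59.

[Tr08] M. Traizet, On the genus of triply periodic minimal surfaces, *J. Differential Geom.* **79** (2008), 243–275.
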